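# Universality of the GUE-corners process for periodic domino tilings and six-vertex models in general domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the GUE-corners process describes the fluctuations at turning points of domino tilings with arbitrary doubly periodic weights, in any domain with three consecutive macroscopic sides of Aztec type. The same holds for every doubly periodic six-vertex model satisfying the FKG lattice condition, integrable or not. In general a side carries several turning points. They give independent GUE-corners processes, and the periodicity survives as independent marks. The proof uses monotonicity and the Gibbs property instead of exact formulas.

## 1. Introduction

### 1.1 Previous results

The *GUE-corners process* $G=(G^k_i)_{1\le i\le k}$ consists of the eigenvalues $G_1^k\le\dots\le G_k^k$ of the $k\times k$ corners of an infinite GUE matrix with entries of variance 1. Johansson–Nordenstam [JN] and Okounkov–Reshetikhin [OR] found it at turning points of random tilings, where the arctic curve touches the boundary. They predicted that it is universal. The best results so far are the following.

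* **General domains.** Aggarwal and Gorin [AG], building on [GP], treat *uniform lozenge* tilings of simply connected domains. They pose the extension to domino tilings and the six-vertex model as a problem.
* **Six-vertex model.** Gorin and Liechty [GL] treat *homogeneous* weights with $\Delta<1$ in the *domain-wall square*. See also [Go, Di, DR].
* **Periodic weights.** Robert and Ruelle [RR] treat the two-periodic Aztec diamond, and expect the same limit for much more general weights. Berggren and Bradinoff [BB] treat a family of $2\times\ell$-periodic Aztec diamonds. They find independent binary marks, and conjecture a $k$-marked limit for period $k$. Mkrtchyan [Mk] treats periodic plane partitions with several turning points.

All these results rest on exact formulas.

### 1.2 The model

A six-vertex configuration is a set of occupied edges of $\mathbb Z^2$ forming up-right paths. The weight of a vertex is determined by its occupied edges:

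| none | all four | bottom, top | left, right | left, top | bottom, right |
|---|---|---|---|---|---|
| $a_1$ | $a_2$ | $b_1$ | $b_2$ | $c_1$ | $c_2$ |

The six weights are positive functions of the vertex $(x,y)$, with period $p$ in each coordinate. We assume they are **attractive**:
$$\max(a_1a_2,\;b_1b_2)\le c_1c_2\quad\text{at every vertex.}\tag{1.1}$$
For homogeneous weights this says $c\ge\max(a,b)$, which includes square ice and all of $\Delta\le0$.

A *domain* is a finite set of vertices in which some edges, including all those leaving the set, are cut. Each half of a cut edge has a prescribed state. Holes are allowed. We assume that a configuration exists, and sample one with probability proportional to the product of its vertex weights.

A *wall of size $L\times N$* is a rectangle $[1,L]\times[1,N]$ in the domain with no interior edge cut, such that in every configuration all edges on its left side are occupied and all edges on its bottom and right sides are empty. Nothing is assumed about its top side or the rest of the domain.

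In a wall, the occupied vertical edges just above row $y$ are at positions $\lambda_1^y<\dots<\lambda^y_y$. We call them the *particles on level $y$*. They interlace: $\lambda_i^{y+1}\le\lambda_i^y\le\lambda_{i+1}^{y+1}$. Put
$$q_y=\Big(\prod_{x=1}^p\frac{b_2(x,y)}{a_1(x,y)}\Big)^{1/p},$$
and let $Q_1<\dots<Q_d$ be the distinct values of $q_y$. Row $y$ has *type* $\tau$ if $q_y=Q_\tau$.

Let $n_\tau(y)$ count the rows in $[1,y]$ of type at most $\tau$. The particle $\lambda^y_i$ has type $\tau$ if $n_{\tau-1}(y)<i\le n_\tau(y)$. If $y_1<y_2<\cdots$ are the rows of type $\tau$, set
$$\xi_i^k(\tau)=\lambda^{y_k}_{n_{\tau-1}(y_k)+i},\qquad 1\le i\le k .$$
Each type corresponds to one turning point. If $d=1$, then $\xi=\lambda$.

### 1.3 Results

**Theorem 1.** *Fix positive, periodic, attractive weights. Take any sequence of domains with walls of size $L_N\times N$, where $L_N=O(N)$. There are $\mu_N(\tau)\in\mathbb R$ and $\sigma_N(\tau)\to\infty$ such that the following hold jointly, in finite-dimensional distributions.*

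1. *The arrays $(\xi(\tau)-\mu_N(\tau))/\sigma_N(\tau)$, $1\le\tau\le d$, converge to independent GUE-corners processes.*
2. *The marks $\xi_i^k(\tau)\bmod p$ converge to independent random variables, independent of these processes. The law of a mark depends only on the weights and on $y_k\bmod p$. If $d=1$, a mark on level $y$ has law*
$$\pi_y(x)\ \propto\ \frac{c_1(x,y)\,c_2(x,y+1)}{b_2(x,y)\,a_1(x,y+1)}\prod_{u=1}^x\frac{b_2(u,y)\,a_1(u,y+1)}{a_1(u,y)\,b_2(u,y+1)} .\tag{1.2}$$

*If $\lambda^N$ is deterministic, one can take $\mu_N(\tau)$ and $\sigma_N(\tau)$ to be the mean and standard deviation of $\xi_1^1(\tau)$.*

Some condition on the weights is necessary, since the conclusion fails for $\Delta>1$ [GL].

**Dominoes.** The midpoints of the edges of $\mathbb Z^2$ form a square lattice, with a four-cycle W, N, E, S (a *cell*) around each vertex. Give this lattice arbitrary positive periodic edge weights $w$. Given a perfect matching, call a horizontal edge occupied if its midpoint is matched in the cell to its right. Call a vertical edge occupied if its midpoint is matched in the cell below. This standard map gives a six-vertex model with
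$$a_1=w_{SE},\quad a_2=w_{NW},\quad b_1=w_{NE},\quad b_2=w_{SW},\quad c_1=a_1a_2+b_1b_2,\quad c_2=1,$$
so (1.1) holds. Any tileable region becomes a domain by cutting the edges whose midpoints lie outside it. The Aztec diamond of order $N$ is a wall of size $N\times N$.

**Corollary 2.** *Theorem 1 holds for domino tilings with arbitrary doubly periodic weights, in any regions with walls of size $O(N)\times N$. For Aztec diamonds with $d=1$, moreover, $\sigma_N\asymp\sqrt N$.*

This establishes the $k$-marked limit conjectured in [BB], with no genericity assumption. It also proves the marked limit predicted in [RR, §4]. In the notation of that paper, (1.2) gives mark weights $a^2(\lambda c^2+d^2)$ and $b^2(c^2+\lambda d^2)$ for the blue particles. Resolving each $c_1$-vertex independently into its two matchings gives $c^2(\lambda a^2+b^2)$ and $d^2(a^2+\lambda b^2)$ for the red ones.

Periodic lozenge tilings are the case $w_{NW}=0$. There a wall can be completely frozen, and we obtain a sharp criterion.

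**Theorem 3.** *Suppose instead that $a_2\equiv0$, with the other hypotheses unchanged. The conclusions of Theorem 1 hold if and only if $\max_x\mathbb P(\xi_1^1(\tau)=x)\to0$ for every $\tau$.*

Unlike the results in §1.1, ours do not evaluate the normalizing constants. In general we prove that $\sigma_N\to\infty$, but not that $\sigma_N\asymp\sqrt N$.

### 1.4 Method

Okounkov and Reshetikhin suggested deriving universality from the classification of unitarily invariant random matrices. Aggarwal and Gorin remark that they did not know how to verify the assumptions this requires. We carry out this approach in four steps.

1. Subsequential limits come from unitarily invariant matrices (§3).
2. These limits have no outlying eigenvalues (§4).
3. Their centre and scale are deterministic (§5).
4. The variance diverges, because the limit shape cannot be confined to a cone (§6).

The path comparisons in §4 are in the style of [CH]. The use of two independent samples in §5 is in the spirit of [Sh, AG]. The exclusion of cones in §6 is related to the regularity theory of [DS], but needs no smoothness of the surface tension.

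## 2. Preliminaries

### 2.1 Monotonicity

Attach the height $h(x,y)=\#\{i:\lambda_i^y\le x\}$ to the face north-east of $(x,y)$. Its rightward and upward increments lie in $\{0,1\}$. Up to a constant, the heights (SW, SE, NW, NE) around a vertex are
$$a_1:0011,\quad a_2:0101,\quad b_1:0112,\quad b_2:0000,\quad c_1:0001,\quad c_2:0111 .$$
Up to a common constant, the only incomparable pairs are $\{0011,0101\}$ and $\{0112,1111\}$. In both cases the minimum and maximum are one $c_1$-vertex and one $c_2$-vertex. So (1.1) is the lattice condition
$$\mathrm{wt}(h\vee h')\,\mathrm{wt}(h\wedge h')\ge \mathrm{wt}(h)\,\mathrm{wt}(h').\tag{2.1}$$

In a general domain we measure heights relative to a fixed configuration. They are single-valued even if there are holes, since the difference of two configurations is a divergence-free flow on $\mathbb Z^2$. Holley's inequality then gives the following.

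**(M)** *Condition two samples $h,h'$ on their heights on a nonempty set of faces. If $h\le h'+m$ on that set, then $h$ is stochastically dominated by $h'+m$ everywhere.*

We also use the *reflection* $x\mapsto-x$, combined with complementing the horizontal edges. It exchanges $a_1\leftrightarrow b_2$ and $a_2\leftrightarrow b_1$, preserves (1.1), and reverses the order of the types.

### 2.2 The law given the top level

Let $\mathbb P_\nu$ be the law of the wall given $\lambda^N=\nu$. It does not depend on the rest of the domain. All particles lie in $[\nu_1,\nu_N]$, so we may regard it as a law on an infinite horizontal strip.

Write $|\lambda^y|=\sum_i\lambda^y_i$. Up to a constant, row $y$ has $|\lambda^y|-|\lambda^{y-1}|$ occupied horizontal edges. The weight of the first $K$ rows is therefore proportional to
$$\Theta(\lambda)\prod_{y\le K}q_y^{|\lambda^y|-|\lambda^{y-1}|}.\tag{2.2}$$
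Here $\Theta>0$ depends only on the positions modulo $p$ and on which interlacing inequalities are equalities. It takes finitely many values for each $K$.

Unless stated otherwise we fix a type $\tau$ and omit it from the notation. Put $X=\xi_1^1$, and let $\mu(\nu)$ and $\sigma(\nu)$ be its mean and standard deviation under $\mathbb P_\nu$.

**Lemma 2.1.** *Under $\mathbb P_\nu$, the variable $(X-\mu(\nu))/(1+\sigma(\nu))$ has exponential tails, uniformly in $N$ and $\nu$.*

*Proof.* Let $f(n)=\mathbb P_\nu(\lfloor X/p\rfloor=n)$. The law $\mathbb P_{\nu+p}$ is the translate of $\mathbb P_\nu$. The lattice operations on heights are the coordinatewise lattice operations on particle positions, interchanged. The four functions theorem [AD], applied to arrays with top levels $\nu$ and $\nu+p$, gives
$$f(n)f(n'-1)\le f(n')f(n-1)\qquad(n'<n).$$
So $f$ is log-concave with no internal zeros. The claim is the standard tail bound for such laws. ∎

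If row $y$ is not of type $\tau$, then levels $y-1$ and $y$ carry equally many particles of type $\tau$. Match them in order. Let $\mathcal D_K$ be the sum of the absolute displacements of matched particles, over all types and all rows $y\le K$. If $d=1$, then $\mathcal D_K=0$.

**Lemma 2.2.** *For each $K$, the variable $\mathcal D_K$ is tight, uniformly in $N\ge K$ and $\nu$.*

*Proof.* Condition on $\lambda^K$. For $\tau<d$, let $E_\tau\ge0$ be the sum of

* the rightward displacements of particles of type $>\tau$ in rows of type $\le\tau$;
* the leftward displacements of particles of type $\le\tau$ in rows of type $>\tau$.

Telescoping the sum of the first $n_\tau(y)$ particles on level $y$ gives
$$\sum_{y\le K\text{ of type}\le\tau}\big(|\lambda^y|-|\lambda^{y-1}|\big)=\sum_{i\le n_\tau(K)}\lambda_i^K+E_\tau .$$
By (2.2), the conditional weight is $e^{-E}$ up to bounded factors, where $E=\sum_{\tau<d}E_\tau\log(Q_{\tau+1}/Q_\tau)$. The function $E$ is linear in the positions and comparable to $\mathcal D_K$.

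There is an array $\lambda_*$ with $E=0$: at each step down, delete one particle of the type of the row. The map $\Phi(\lambda)=\lfloor(\lambda+\lambda_*)/2\rfloor$ preserves the top level and all weak and strict inequalities. It is boundedly many-to-one, and $E(\Phi\lambda)\le E(\lambda)/2+C_K$. Hence $\sum_\lambda e^{-E/2}\le C'_K\sum_\lambda e^{-E}$, so $\mathbb E\,e^{E/2}$ is bounded. ∎

The *string* of $\xi_i^k$ consists of this particle and those successively matched to it on the levels $y_k\le y<y_{k+1}$. For an array $\xi$ put
$$J_i^k(\xi)=\big[\max(\xi_i^{k+1},\xi_{i-1}^{k-1}),\ \min(\xi_{i+1}^{k+1},\xi_i^{k-1})\big],$$
omitting entries that do not exist.

**Lemma 2.3.** *Condition on everything except a rigid shift of the string of $\xi_i^k$ by a multiple of $p$. Then $\xi_i^k$ ranges over an arithmetic progression of step $p$. Its interior points have equal probabilities, and its two extreme points have comparable ones. The extreme points are within $C(1+\mathcal D_{y_{k+1}})$ of the endpoints of $J_i^k(\xi)$.*

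*Proof.* The shift does not change $\mathcal D=\mathcal D_{y_{k+1}}$. It does not change the product in (2.2), because $q_{y_k}=q_{y_{k+1}}$. The factor $\Theta$ changes only when an interlacing inequality between the string and another particle is an equality. This can happen only at an extreme shift.

Up to $O(1+\mathcal D)$, the constraints from particles of type $\tau$ amount to $\xi_i^k\in J_i^k(\xi)$. The leftmost particle of type $>\tau$ moves right only in rows of type $\le\tau$, and those moves are counted in $\mathcal D$. On all levels up to $y_{k+1}$ it therefore lies to the right of $\xi_{k+1}^{k+1}-\mathcal D$. So higher types impose no further constraint, up to $O(1+\mathcal D)$. Lower types are symmetric. ∎

## 3. Subsequential limits

Call a random array $\zeta$ *invariant* if it has the law of the corner eigenvalues of an infinite random Hermitian matrix whose law is invariant under unitary conjugation. We use the following theorem of Pickrell, Olshanski–Vershik and Borodin–Olshanski [Pi, OV, BO].

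**Classification.** *For an invariant array, the limits*
$$x_j^+=\lim_{k\to\infty}\max(\zeta_{k+1-j}^k,0)/k,\qquad x_j^-=\lim_{k\to\infty}\max(-\zeta_j^k,0)/k$$
*exist almost surely and are square-summable in $j$. If they all vanish almost surely, then $\zeta$ has the law of $\alpha+\beta G$, with $(\alpha,\beta)\in\mathbb R\times[0,\infty)$ independent of $G$. The law of $G$ is extreme among invariant laws.*

**Proposition 3.1.** *Suppose that $S_N\ge1$ and that $(X-U_N)/S_N$ is tight under $\mathbb P_{\nu_N}$, for deterministic $U_N,S_N$. Then every entry of $(\xi-U_N)/S_N$ is tight. If $S_N\to\infty$, every subsequential limit is invariant.*

*Proof.* For $B\gg A\ge1$, Lemma 2.3 applied to $\xi_k^k$ gives
$$\mathbb P(\xi_{k+1}^{k+1}>U_N+BS_N)\le\mathbb P(|\xi_k^k-U_N|>AS_N)+\mathbb P(\mathcal D_{y_{k+1}}>A)+O(A/B).$$
There is a symmetric bound for $\xi_1^{k+1}$. Tightness follows by induction on $k$.

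Let $S_N\to\infty$, and let $\zeta$ be a limit. By Lemmas 2.2 and 2.3, $\zeta$ interlaces, and its law is preserved by replacing $\zeta_i^k$ with a uniform point of $J_i^k(\zeta)$. This operation is continuous in $\zeta$, also when the interval is degenerate, which justifies the passage to the limit.

Fix level $K$. We claim that at most one law on the lower levels is preserved by all these operations. Realize each as
$$\zeta_i^k\mapsto(1-V)\min J_i^k+V\max J_i^k,\qquad V\text{ uniform on }[0,1].$$
These maps are 1-Lipschitz for the supremum norm. Sweep through the entries in a linear extension of the interlacing order. If every $V$ in the sweep is $0$, every array is sent to the minimal one. If every $V$ is at most $\varepsilon$, the image has diameter $O(\varepsilon)$. Such a sweep eventually occurs, so the distance between two coupled chains tends to $0$. This proves the claim.

For a Haar-conjugated matrix with simple spectrum, the corner eigenvalues are uniform on the interlacing polytope [Ba]. Their law is thus preserved by the operations. By continuity this holds for every spectrum. So it is the conditional law of the lower levels of $\zeta$ given $\zeta^K$. The Haar conjugates of $\operatorname{diag}(\zeta^K)$ then have consistent laws as $K$ varies, and $\zeta$ is invariant. ∎

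## 4. There are no outliers

### 4.1 Repelling paths

For $0\le\tau\le d$ and $j\in\mathbb Z$, put
$$T_j(y)=\lambda^y_{n_\tau(y)+1-j},$$
where $\lambda^y_i=-\infty$ for $i\le0$ and $\lambda^y_i=+\infty$ for $i>y$. These paths are the level lines of $h(x,y)-n_\tau(y)$, numbered from right to left. For $\tau\ge1$ we have $\xi^k_{k+1-j}=T_j(y_k)$. The paths step weakly right in rows of type $\le\tau$ (*right rows*), and weakly left in the others (*left rows*).

Divide all weights by $a_1$ in right rows and by $b_2$ in left rows. An isolated step from $x$ to $x'$ in row $y$ then has the following weight $K_y(x,x')$, with all weights evaluated in that row:
$$\text{right row:}\quad K_y(x,x)=\tfrac{b_1}{a_1}(x),\qquad K_y(x,x')=\tfrac{c_2}{a_1}(x)\,\tfrac{c_1}{a_1}(x')\prod_{x<u<x'}\tfrac{b_2}{a_1}(u)\quad(x'>x);$$
$$\text{left row:}\quad K_y(x,x)=\tfrac{a_2}{b_2}(x),\qquad K_y(x,x')=\tfrac{c_2}{b_2}(x)\,\tfrac{c_1}{b_2}(x')\prod_{x'<u<x}\tfrac{a_1}{b_2}(u)\quad(x'<x).$$
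Steps in the other direction have weight $0$.

Two neighbouring paths $T<T'$ must satisfy $T(y)\le T'(y-1)$ in right rows and $T(y-1)\le T'(y)$ in left rows. An equality contributes the additional factor $a_1a_2/(c_1c_2)$ or $b_1b_2/(c_1c_2)$, respectively. Let $I(T',T)$ be the product of these factors and the indicators of the constraints.

By (1.1), $0\le I\le1$. For fixed $T'$, the function $I$ is a product of nonincreasing functions of the individual $T(y)$. For fixed $T$, it is a product of nondecreasing functions of the $T'(y)$.

Given all particles except $T_j(y)$ for $m<y<M$, the law of $T_j$ is proportional to
$$I(T_{j-1},T_j)\,I(T_j,T_{j+1})\prod_{m<y\le M}K_y(T_j(y-1),T_j(y)).\tag{4.1}$$
For $x_1<x_2$ and $x_1'<x_2'$ we have
$$K_y(x_1,x_1')K_y(x_2,x_2')\ge K_y(x_1,x_2')K_y(x_2,x_1').\tag{4.2}$$
Indeed, if the right side is nonzero, the two sides are equal unless it contains a step of length zero. In that case (4.2) is (1.1).

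Put $Q_0=0$ and $Q_{d+1}=\infty$. For allowed steps, $K_y(x,x')\asymp q_y^{x'-x}$. So $K_y(x,x')z^{x-x'}$ is summable in $x'$ whenever $Q_\tau<z<Q_{\tau+1}$. Apply the Perron–Frobenius theorem to the residues modulo $p$, over one vertical period. It gives $\kappa=\kappa(z)$ and a positive periodic function $H$ such that
$$P_y(x,x')=K_y(x,x')\,z^{x-x'}e^{-\kappa}\,H_y(x')/H_{y-1}(x)\tag{4.3}$$
are Markov kernels. We call this chain the *tilted walk*. Its bridges have weights proportional to $\prod K_y$.

### 4.2 Linear barriers

**Lemma 4.1.** *Let $\tau\ge1$ and $\varepsilon,\eta\in(0,1)$. There are $A$ and $s_0$ with the following property. Let $\ell$ be an affine function of slope $s\ge s_0$, let $y_j\le m<M\le N$, and condition as in (4.1).*

*(a) Suppose $T_j\ge\ell$ at $m$ and at $M$, and $T_{j-1}\ge\ell$ on $[m,M]$. With probability at least $1-\eta$,*
$$T_j(y)\ge\ell(y)-s(A+\varepsilon(y-m))\quad\text{on }[m,M].$$

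*(b) Suppose $T_j\le\ell$ at $m$ and at $M$, and $T_{j+1}\le\ell$ on $[m,M]$. With probability at least $1-\eta$,*
$$T_j(y)\le\ell(y)+s(A+\varepsilon(y-m))\quad\text{on }[m,M].$$

*Proof.* Take $z=Q_\tau e^{1/\theta}$ with $\theta$ large. For each row, the sums of $K_y(x,x')z^{x-x'}$ over residue classes of $x'$ are all comparable, uniformly in $x$ and $\theta$. Hence the ratios $H_y(x)/H_y(x')$ are uniformly bounded.

In a row of type $\tau$, a step $n\ge1$ therefore has probability proportional to $e^{-n/\theta}$ times a periodic function bounded above and below. The step has conditional mean $\theta+O(1)$ and variance $O(\theta^2)$. In other rows both are $O(1)$.

Choose $\theta$ so that its product with the density of rows of type $\tau$ is $(1-\varepsilon/2)s$. Start the tilted walk $Y$ at $Y(m)=\lfloor\ell(m)-As/2\rfloor$. Apply Doob's inequality on dyadic intervals to its martingale part. For large $A$ and $s_0$, the event
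$$\mathcal A=\{\ell(y)-s(A+\varepsilon(y-m))\le Y(y)<\ell(y)-s\ \text{ for all }y\in[m,M]\}$$
has probability at least $1-\eta$, whatever $M$ is.

Reweight $Y$ by $I(T_{j-1},Y)\mathbf 1\{Y(M)\le T_j(M)\}$. This factor is at most 1 and equals 1 on $\mathcal A$. So $\mathcal A$ still has probability at least $1-\eta$.

The reweighted law is a mixture of laws of the form (4.1), with smaller endpoints and without the nondecreasing factor $I(\cdot,T_{j+1})$. By (4.2) and Holley's inequality, $T_j$ dominates it. This proves (a).

For (b), use slope $(1+\varepsilon/2)s$, start at $\lceil\ell(m)+As/2\rceil$, and reverse the inequalities. ∎

**Proposition 4.2.** *Let $\nu_N\subset[1,L_N]$ and $\sigma(\nu_N)\to\infty$. Every subsequential limit $\zeta$ of $(\xi-\mu(\nu_N))/\sigma(\nu_N)$ has the form $\alpha+\beta G$.*

*Proof.* By Proposition 3.1, the classification and reflection, it suffices to prove that $x_1^+=0$ almost surely. Measure positions from $\mu(\nu_N)$, in units of $\sigma(\nu_N)$. By Lemma 2.2, $T_j(y)$ converges to $\zeta^k_{k+1-j}$ for $y_k\le y<y_{k+1}$ and $j\le k$.

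Suppose $\mathbb P(x_1^+>0)>0$. Since $x_j^+\to0$, there are $v,B,\delta>0$ and $r\ge2$ with the following property. Put $m=y_r$. For every fixed $K$, the event $\mathcal E$ that
$$-B<T_r(m),\qquad T_1(m)<B,$$
$$T_1(y)>3v(y-m)-B,\qquad T_r(y)<\tfrac v3(y-m)+B\qquad(m\le y\le K)$$
satisfies $\liminf_N\mathbb P(\mathcal E)\ge\delta$.

Choose $\varepsilon$ with $(1-\varepsilon)^r\ge\frac12$ and $(1+\varepsilon)^r\le2$. Put $\eta=\delta/(4r)$ and take $A$ from Lemma 4.1. Fix $K$ with
$$v(K-m)/6>2B+2rAv .$$
Let $\ell(y)=v(y-m)-B$. Its slope in lattice units tends to infinity, so Lemma 4.1 applies for large $N$.

Let $M_0$ be the first level $y\ge m$ with $T_0(y)<\ell(y)$, or $N$ if there is none. Since $L_N=O(N)$, all particles on level $N$ lie to the left of $\ell(N)$ for large $N$. In either case,
$$T_j(M_0)<\ell(M_0)\quad\text{for all }j\ge1 .$$
On $\mathcal E$ we have $M_0>K$. Let $M_1<M_0$ be the last level in $[m,M_0]$ at which $T_r\ge\ell$. It exists on $\mathcal E$.

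The event $\{M_0=M\}$ depends only on $T_0$. The event $\{M_1=M\}$ depends only on $T_0$ and on $T_r$ at levels $\ge M$. Summing over $M$, we may therefore use Lemma 4.1 on $[m,M_0]$ and on $[m,M_1]$.

Apply (a) on $[m,M_1]$ successively to $T_1,\dots,T_r$, each time with the line produced by the previous application. On $\mathcal E$, outside an event of probability $r\eta$,
$$T_r(y)\ge\tfrac v2(y-m)-B-rAv\quad\text{on }[m,M_1].$$
By the choice of $K$, this forces $M_1<K$. Consequently $T_r\le\ell+2B$ on all of $[m,M_0]$.

Now apply (b) on $[m,M_0]$ successively to $T_{r-1},\dots,T_1$, starting with the line $\ell+2B$. Outside a further event of probability $r\eta$,
$$T_1(K)\le2v(K-m)+B+2rAv .$$
This is impossible on $\mathcal E$. So $\mathbb P(\mathcal E)\le2r\eta=\delta/2$, a contradiction. ∎

## 5. The centre and the scale are deterministic

Changing the centre or scale of $\alpha+\beta G$ changes heights on level $k$ by an amount of order $\sqrt k$. Conditioning on the first $m$ levels changes them by at most $m$, in the sense of (M). We play these two facts against each other.

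**Lemma 5.1.** *Let $\xi,\xi'$ come from two independent samples in any sequence of domains with walls of height $N\to\infty$. Suppose that, for some possibly random $U_N$ and $S_N>0$,*
$$\Big(\frac{\xi-U_N}{S_N},\frac{\xi'-U_N}{S_N}\Big)\Longrightarrow(\zeta,\zeta')=(\alpha+\beta G,\ \alpha'+\beta'G'),$$
*where $\beta,\beta'\ge0$, and $G$, $G'$, $(\alpha,\beta,\alpha',\beta')$ are independent. Then $(\alpha,\beta)=(\alpha',\beta')$ almost surely.*

*Proof.* Let $\mathcal F_m$ be generated by the first $m$ levels of both samples. Given $\mathcal F_m$, the samples are independent, and their heights on those levels differ by at most $m$. If a random variable $Y$ is dominated by an independent $Y'$, then $\mathbb P(Y>Y')\le\frac12$. So (M) gives, for every $\mathcal F_m$-measurable face $f$ of the wall,
$$\mathbb P\big(h(f)>h'(f)+m\mid\mathcal F_m\big)\le\tfrac12 .\tag{5.1}$$

For $\theta\in\{\frac13,\frac23\}$ put $t_\theta=\theta\zeta_1^1+(1-\theta)\zeta'^{\,1}_1$ and
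$$D_k=\#\{i:\zeta_i^k<t_\theta\}-\#\{i:\zeta'^{\,k}_i\le t_\theta\}.$$
The count $\#\{i:\xi_i^k\le x\}$ equals $h(\lfloor x\rfloor,y_k)-n_{\tau-1}(y_k)$, truncated to $[0,k]$. We can therefore iterate (5.1) above the point $\theta X+(1-\theta)X'$. Since $D_k$ is lower semicontinuous in the arrays, we obtain in the limit
$$\mathbb P\big(D_{k_i}>y_{k_{i-1}}\text{ for }1\le i\le n\big)\le2^{-n}\qquad(1\le k_0<\dots<k_n).$$
Choosing the $k_i$ to grow quickly shows that $D_k$ cannot tend to $+\infty$ in probability on an event of positive probability.

By eigenvalue rigidity [EYY], locally uniformly in $u$,
$$\#\{i:G_i^k\le u\}=k/2+u\sqrt k/\pi+o_{\mathbb P}(\sqrt k).\tag{5.2}$$
On the event $(\alpha,\beta)\ne(\alpha',\beta')$ we almost surely have $\zeta_1^1\ne\zeta'^{\,1}_1$. The quantities
$$u_\theta=(t_\theta-\alpha)/\beta,\qquad u'_\theta=(t_\theta-\alpha')/\beta'$$
are then well defined in $[-\infty,\infty]$. They differ for at least one $\theta$:

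* if $\beta,\beta'>0$, two distinct affine functions cannot agree at two distinct points;
* if exactly one of $\beta,\beta'$ vanishes, exactly one of $u_\theta,u_\theta'$ is infinite;
* if both vanish, they are opposite infinities.

Where $u_\theta>u'_\theta$, (5.2) gives $D_k\to+\infty$ in probability. That event is therefore null. Exchanging the samples excludes $u_\theta<u_\theta'$. ∎

**Proposition 5.2.** *If $\nu_N\subset[1,L_N]$ and $\sigma(\nu_N)\to\infty$, then $(\xi-\mu(\nu_N))/\sigma(\nu_N)\Rightarrow G$ under $\mathbb P_{\nu_N}$.*

*Proof.* The arrays are tight, and every limit has the form $\alpha+\beta G$. By Lemma 5.1, $(\alpha,\beta)$ equals an independent copy of itself, so it is constant. By Lemma 2.1, $\alpha+\beta G_1^1$ has mean 0 and variance 1. ∎

## 6. The variance diverges

**Theorem 6.1.** *For every type, $\min_{\nu\subset[1,L_N]}\sigma(\nu)\to\infty$.*

We use the variational principle of Lammers and Tassy [LT, Theorem 4.10 and its corollary]. For our model it gives the following.

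**Variational principle.** *There is a lower semicontinuous convex function $F$ on $[0,1]^2$, finite on $(0,1)^2$, with the following property. Let $\Omega$ be a convex polygon, and let $g_0$ have gradient in a compact subset of $(0,1)^2$. Consider the model on a discretization of $n\Omega$, with boundary heights whose rescalings converge to $g_0$. Then $-n^{-2}\log Z_n$, where $Z_n$ is the partition function, converges to the minimum of*
$$\mathcal I(g)=\int_\Omega F(\nabla g)\quad\text{over }g\text{ with }\nabla g\in[0,1]^2\text{ and }g=g_0\text{ on }\partial\Omega .$$
*The rescaled height function concentrates on the set of minimizers.*

The minimizers form a compact set. It is closed under pointwise minimum, because
$$\mathcal I(g\vee g')+\mathcal I(g\wedge g')=\mathcal I(g)+\mathcal I(g').\tag{6.1}$$
So there is a least minimizer.

Let $\rho_\tau=\lim n_\tau(y)/y$.

**Lemma 6.2.** *For $0\le\tau<d$, the function $F$ is not affine on any open segment in $(0,1)^2$ with endpoint $(0,\rho_\tau)$.*

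*Proof.* Let the segment have direction $(1,-v)$. If $\tau=0$, then $v<0$.

The function $\kappa$ in (4.3) is smooth and convex in $\log z$, and the tilted walk has velocity $-d\kappa/d\log z$. Moreover $\kappa\to\infty$ at both ends of $(Q_\tau,Q_{\tau+1})$, except that it stays bounded as $z\to0$ when $\tau=0$. So we can choose $z$ to give velocity $v$.

Fix a path $\gamma(y)=vy+O(1)$ with allowed steps. For a large integer $W$, its translates by $W\mathbb Z$ form a configuration of slope $(0,\rho_\tau)+(1,-v)/W$. Let $r\sim n/W$ consecutive paths vary between levels $0$ and $n$, keeping their endpoints and all other paths fixed.

Let $\Pi_n$ be the expectation, for $r$ independent tilted walks, of the product of all factors $I$ and the indicator that the endpoints are correct. By (4.3) and the variational principle,
$$F\big((0,\rho_\tau)+(1,-v)/W\big)=F_0-\frac{\kappa+v\log z}{W}+\frac{c(W)}W,\qquad c(W)=-\lim_n\frac{\log\Pi_n}{rn}.$$
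Here $F_0$ accounts for the division by $a_1$ or $b_2$, and does not depend on $W$.

First, $c(W)>0$. As long as the paths are ordered, each level contains at least $r/5$ disjoint neighbouring pairs at distance at most $4W$. Independently, each pair crosses at the next step with probability bounded below in terms of $W$. Since $I\le1$, this gives $\Pi_n\le e^{-c'rn}$ with $c'=c'(W)>0$.

Second, $c(W)\to0$. Require each walk to stay within $W/3$ of its own straight line, so that all factors $I$ equal 1. The walk obeys the invariance principle for finite-state Markov additive processes. Its variance is positive, since given the residues its steps are independent and nondegenerate. In each block of $W^2$ rows, a walk starting in the central half of its tube therefore stays in the tube and ends in the central half with probability bounded below. Reaching the prescribed endpoint costs a factor depending only on $W$. So $c(W)=O(W^{-2})$.

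An affine function of $1/W$ cannot be both positive and $o(1/W)$. ∎

**Lemma 6.3.** *Let $\varphi$ be convex on $[u_1,u_2]$, and put $g_\varphi(x,y)=y\varphi(x/y)$. Suppose that its gradients*
$$\Gamma(u)=(\varphi'(u),\ \varphi(u)-u\varphi'(u))$$
*lie in a compact subset of $(0,1)^2$. Suppose also that $g_\varphi$ minimizes $\mathcal I$ on every truncated sector $\{u_1<x/y<u_2,\ R^{-1}<y<R\}$. Then $F$ is affine on the convex hull of these gradients.*

*Proof.* For $\chi\in C_c^\infty(u_1,u_2)$, perturb $g_\varphi$ by a small positive multiple of $y^{-1}\chi(x/y)$, cut off over $y\in[\frac12,1]$ and $y\in[R,2R]$. Write $F'(\cdot\,;\cdot)$ for the one-sided directional derivative. The first variation is
$$\log R\int F'\big(\Gamma(u);(\chi',-u\chi'-\chi)\big)\,du+O(1).$$
Letting $R\to\infty$ shows that this integral is nonnegative.

The functional $V\mapsto\int F'(\Gamma;V)\,du$ is continuous and sublinear on $L^1$. By Hahn–Banach, there is a bounded measurable selection $S(u)\in\partial F(\Gamma(u))$ with
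$$\int S\cdot(\chi',-u\chi'-\chi)\,du=0\quad\text{for all }\chi .$$
Thus $\psi=S_1-uS_2$ has a Lipschitz version, and $\psi'=-S_2$.

From now on $u,u'$ lie in a set of full measure where these relations hold and $\varphi$ is differentiable. Put
$$m_u(t)=S(u)\cdot(1,-t)=\psi(u)+\psi'(u)(t-u).$$
Since $d\Gamma(t)=(1,-t)\,d\varphi'(t)$, the subgradient inequalities give, for $u<u'$,
$$\int_u^{u'}m_u\,d\varphi'\le F(\Gamma(u'))-F(\Gamma(u))\le\int_u^{u'}m_{u'}\,d\varphi' .$$
Sum these over fine partitions, using $|m_u(t)-\psi(t)|\le C|t-u|$. The middle term then equals $\int_u^{u'}\psi\,d\varphi'$. So, with an oriented integral,
$$0\le F(\Gamma(u'))-F(\Gamma(u))-S(u)\cdot(\Gamma(u')-\Gamma(u))=\int_u^{u'}(\psi-m_u)\,d\varphi' .$$

Choose $u$ with $\psi'(u)\ge\operatorname{ess\,sup}\psi'-\varepsilon$. Then $\psi(t)-m_u(t)\le\varepsilon(t-u)$ for $t>u$, and the reverse inequality holds for $t<u$. The oriented integral is therefore at most $C\varepsilon$ for every $u'$.

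Letting $\varepsilon\to0$ produces an affine minorant of $F$ that agrees with $F$ at every $\Gamma(u')$. By convexity they agree on the convex hull. ∎

*Proof of Theorem 6.1.* Suppose that $\sigma(\nu_N)$ is bounded along a subsequence, for some type.

**Step 1: a Gibbs measure on the half-plane.** Translate by multiples of $p$ so that the mean for this type is bounded. Pass to a subsequence along which the means and standard deviations of all types converge in $[-\infty,\infty]$. Call a type *visible* if both its limits are finite.

Particles of visible types are tight, by Proposition 3.1 and Lemma 2.2. Particles of other types leave every bounded set in probability. This follows from the same two results if the standard deviation is bounded, and from Proposition 5.2 if it diverges.

Let $\tau_-\le\tau_+$ be the extreme visible types. On each level $y\ge p$ all types are present. So particles of type $>\tau_+$ tend to $+\infty$, and those of type $<\tau_-$ tend to $-\infty$. Along a further subsequence, the heights converge locally in law to a Gibbs height function $h$ on $\mathbb Z\times\mathbb Z_{\ge0}$.

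**Step 2: its particles lie in a cone.** Use the paths of §4 with $\tau=\tau_+$, and put $m=p$. Take an integer $A$ from Lemma 4.1 for $\varepsilon=\frac12$ and $\eta=\frac1{10}$. Set $K=m+2A+2$ and $\ell(y)=T_1(m)+s(y-m)$.

For fixed $R$, let $M$ be the last level in $[m,R]$ with $T_1(M)\ge\ell(M)$. With probability tending to 1, $T_0\ge\ell$ on $[m,R]$. Lemma 4.1(a) gives
$$\mathbb P(M\ge K)\le\tfrac1{10}+\mathbb P\big(T_1(K)-T_1(m)\ge s\big)+o(1).$$
By tightness this is at most $\frac15+o(1)$ for a large $s$ independent of $R$. So in the limit, with probability at least $\frac45$, we have $T_1(y)<\ell(y)$ for all $y\ge K$. To the right of $T_1(y)$, the limiting height is $n_{\tau_+}(y)$. Reflection gives the corresponding statement on the left.

Now reveal $h(x,1),\dots,h(x,y)$ one at a time, as in [CEP]. By (M) and Azuma's inequality,
$$\mathbb P\big(|h(x,y)-\mathbb Eh(x,y)|>t\big)\le2e^{-t^2/(2y)} .$$
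This holds for finite $N$ and passes to the limit.

Let $\mathcal G$ be the set of locally uniform limit points of $\mathbb Eh(R\,\cdot)/R$ as $R\to\infty$. It is nonempty, compact, and invariant under the dilations $g\mapsto g(R\,\cdot)/R$. Each $g\in\mathcal G$ is a limit in probability of rescalings of $h$. So, for a fixed $C$,
$$g=\rho y\ \text{ for }x\le-Cy,\qquad g=\rho'y\ \text{ for }x\ge Cy,$$
where $\rho=\rho_{\tau_--1}<\rho'=\rho_{\tau_+}$.

**Step 3: convex minorants are minimizers.** Let $\mathcal G'\subset\mathcal G$ be nonempty and dilation invariant. Its pointwise infimum has the form $\underline g=yf(x/y)$, with $f$ Lipschitz and nondecreasing.

Let $\varphi\le f$ be convex on an interval and affine on each component of $\{\varphi<f\}$. Suppose the gradients of $g_\varphi$ lie in a compact subset of $(0,1)^2$. We claim that Lemma 6.3 applies to $\varphi$.

Fix a truncated sector $\Omega$, and let $g_*$ be the least minimizer with boundary values $g_\varphi$. Every $g\in\mathcal G'$ satisfies $g\ge g_\varphi$ on $\overline\Omega$. The Gibbs property, (M) and the variational principle show that $g$ lies above some minimizer. Hence $g_*\le\underline g$.

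We have $\mathcal I(g_\varphi-\phi)\ge\mathcal I(g_\varphi)$ for every Lipschitz $\phi\ge0$ vanishing on $\partial\Omega$. Indeed, if $F$ and the convex function $g_\varphi$ are smooth, the difference is at least
$$-\int\nabla F(\nabla g_\varphi)\cdot\nabla\phi=\int\phi\,\operatorname{tr}(D^2F\,D^2g_\varphi)\ge0 .$$
In general, replace $F$ by a Lipschitz convex minorant agreeing with it near the range of $\nabla g_\varphi$, and mollify both functions.

So $\mathcal I(g_*\wedge g_\varphi)\ge\mathcal I(g_\varphi)$. By (6.1), $g_*\vee g_\varphi$ is a minimizer. It equals $g_\varphi$ on $\partial\Omega$ and on every ray where $\varphi=f$. On each remaining subsector $g_\varphi$ is linear, so Jensen's inequality gives $\mathcal I(g_\varphi)\le\mathcal I(g_*\vee g_\varphi)$. This proves the claim.

**Step 4: $\inf_{g\in\mathcal G'}g(0,1)=0$.** Let $u_0=\max\{u:f(u)=\rho\}$. It suffices to show that $\rho=0$ and $u_0\ge0$. Suppose not. Since $\rho<1$, the vector $(1,-u)$ then points from $(0,\rho)$ into $(0,1)^2$ for all $u$ near $u_0$.

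Let $\varphi$ be the convex envelope of $f$ on $[u_0,u_0+1]$. It equals $\rho$ at $u_0$ and exceeds $\rho$ to the right. There are two cases.

* *Case $\varphi'(u_0+)=0$.* Then $\Gamma(u)=(0,\rho)+\int_{u_0}^u(1,-t)\,d\varphi'(t)$. Fix $u_2>u_0$ close to $u_0$. Step 3 applies on $[u_1,u_2]$ for every $u_1\in(u_0,u_2)$. Letting $u_1\downarrow u_0$ shows that $F$ is affine on a convex subset of $(0,1)^2$ whose closure contains $(0,\rho)$.
* *Case $\varphi'(u_0+)>0$.* For small $0<\varepsilon_1<\varepsilon_2$, Step 3 applies to $\rho+\max(\varepsilon_1(u-u_0),\varepsilon_2(u-u_0))$ on $[u_0-1,u_0+1]$. So $F$ is affine between the points $(0,\rho)+\varepsilon_i(1,-u_0)$. Let $\varepsilon_1\downarrow0$.

Both cases contradict Lemma 6.2.

**Step 5: conclusion.** Reflection sends $g$ to $y-g(-x,y)$. So Step 4 also gives $\sup_{g\in\mathcal G'}g(0,1)=1$ for every nonempty dilation-invariant $\mathcal G'$.

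By Step 4 and compactness, some $g\in\mathcal G$ has $g(0,1)=0$. Then $g(0,y)=0$ for $y\le1$. A limit point of $g(R\,\cdot)/R$ as $R\to0$ belongs to $\mathcal G$ and vanishes on the whole vertical axis. Its dilations form a set $\mathcal G'$ with $\sup_{\mathcal G'}g(0,1)=0$. This is a contradiction. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

First fix a sequence of top levels $\nu_N$. By Theorem 6.1 and Proposition 5.2, each normalized array converges to $G$.

*Independence.* Take a joint subsequential limit of all arrays and marks. The shift in Lemma 2.3 changes neither the marks nor the particles of other types. So the proof of Proposition 3.1 shows that each limiting array is invariant conditionally on the marks and the other arrays. Its unconditional law is that of $G$, which is extreme. Hence its conditional law is almost surely that of $G$.

*Marks.* Resample the whole string of $\xi_i^k$, given all other particles. Its displacements are tight by Lemma 2.2. The entries of $G$ are distinct, so the distance from the string to the ends of its available interval tends to infinity in probability.

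Away from these ends, the weight of the string is a product of kernels $K_y$. Up to a factor depending only on the other particles, it is a fixed function of the mark and the displacements. This function is summable in the displacements, and is determined by the weights and $y_k\bmod p$.

The conditional law of the mark therefore converges in probability to the normalized sum of this function over displacements. As this limit is deterministic, the marks are asymptotically independent.

If $d=1$, the string is one particle, at position $x$ on level $y$. The vertices around it in rows $y$ and $y+1$ contribute
$$\prod_{u<x}b_2(u,y)a_1(u,y+1)\ \cdot\ c_1(x,y)c_2(x,y+1)\ \cdot\ \prod_{u>x}a_1(u,y)b_2(u,y+1),$$
with $u$ ranging over the available interval. This is proportional to (1.2).

*General domains.* The sequence $\nu_N$ was arbitrary, so all these convergences are uniform in $\nu$. It remains to replace $\mu(\nu)$ and $\sigma(\nu)$ by constants. Take two independent samples in the domain, with top levels $\nu$ and $\nu'$. Put
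$$U_N=\mu(\nu),\qquad S_N=\sigma(\nu)+\sigma(\nu')+|\mu(\nu)-\mu(\nu')| .$$
By uniformity, every subsequence has a further subsequence satisfying the hypothesis of Lemma 5.1. Therefore, in probability,
$$\frac{\mu(\nu)-\mu(\nu')}{\sigma(\nu')}\to0,\qquad\frac{\sigma(\nu)}{\sigma(\nu')}\to1 .\tag{7.1}$$
By Fubini's theorem, (7.1) also holds for some deterministic sequence $\nu'=\nu_N'$. Take $\mu_N=\mu(\nu_N')$ and $\sigma_N=\sigma(\nu_N')$. ∎

### Proof of Corollary 2

It remains to show that $\operatorname{Var}\lambda_1^1\asymp N$ in the Aztec diamond. We may take $p$ even.

Generalized domino shuffling [Pr] samples the diamond of order $N$ through diamonds of orders $n=1,\dots,N$. Their weights are $p$-periodic and related by urban renewal. Let $X_n$ be the position of $\lambda_1^1$ at step $n$. It is the unique cell of the first row in which a pair of dimers is created. The choice of that pair determines $X_{n+1}-X_n\in\{0,1\}$. The odds of the two choices are the *face weight* $w_{NW}w_{SE}/(w_{NE}w_{SW})$ of the cell.

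These face weights are uniformly bounded above and below. Indeed, on the $p\times p$ torus, urban renewal multiplies the partition functions of all homology classes by a common factor [GK]. Normalize the weights so that these partition functions stay constant. Then every perfect matching has weight at most $C$.

The four extreme classes consist of single matchings which partition the edges, so the product of all edge weights is constant. By König's theorem, every perfect matching belongs to a partition of the edges into four perfect matchings. Its weight is therefore also bounded below. Each face weight is the ratio of the weights of two perfect matchings.

Thus $X_n$ has steps in $\{0,1\}$, with probabilities bounded below and depending only on $n$ and $X_n\bmod p$. The residue chain satisfies a uniform Doeblin condition in $p$ steps. Covariances of the steps decay exponentially, so $\operatorname{Var}X_N\le CN$.

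Given the residues at times in $2p\mathbb Z$, the increments over the intervening blocks are independent. Each takes at least two values with probabilities bounded below. So $\operatorname{Var}X_N\ge cN$. ∎

### Proof of Theorem 3

The condition is necessary because $G_1^1$ has no atoms and $\sigma_N\to\infty$.

If $a_2\equiv0$, the inequalities $\lambda_i^y\le\lambda_i^{y-1}$ become strict. Sections 2–5 then need one change. When constructing $\lambda_*$ in Lemma 2.2, also move the particles to the left of the deleted one by $+1$. This gives $E(\lambda_*)\le C_K$, which suffices. The reflected case $b_1\equiv0$ is symmetric.

In place of Theorem 6.1 we use the hypothesis, which gives $|X-X'|\to\infty$ in probability for independent samples. Let $S_N$ be as in the proof of Theorem 1. Since $\mathbb E[(X-X')^2\mid\nu,\nu']\le S_N^2$, we have $S_N\to\infty$ in probability.

Where $\sigma(\nu)/S_N$ is bounded below, Proposition 5.2 applies. Where it tends to 0, so does $(\xi-\mu(\nu))/S_N$, by Proposition 3.1. So Lemma 5.1 still applies along subsequences. It yields (7.1), and hence $\sigma(\nu)\to\infty$ in probability. The rest of the proof of Theorem 1 is unchanged. ∎
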